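\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HOH}{\mathsf{HH}}
\newcommand{\id}{\mathsf{id}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\RHom}{\mathsf{RHom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Tw}{\mathsf{Tw}}

\theoremstyle{plain}
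\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Chains of admissible subcategories in dimension four]{Hochschild homology and chains of admissible subcategories in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hochschild homology is additive in semiorthogonal decompositions, so it bounds the number of those components which it detects. We show that already in dimension four there is no bound on the number of the remaining ones. Namely, we construct a smooth projective rational fourfold whose derived category contains infinitely many pairwise orthogonal phantom subcategories. Thus Kuznetsov's Noetherian Conjecture fails in every dimension at least four. The dimension is controlled by an embedding theorem, which realizes on rational fourfolds the categories of twisted complexes over a large class of DG-algebras concentrated in degrees from $0$ to $3$.
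\end{abstract}

\maketitle

\section{Introduction}

Hochschild homology and cohomology of admissible subcategories were studied by Kuznetsov in~\cite{K}. If $X$ is a smooth projective variety, $\CA\subset\D^b(X)$ is admissible, and $P\in\D^b(X\times X)$ is the kernel of a projection onto $\CA$, he proved that
$$
\HOH^\bullet(\CA)\cong\Hom^\bullet(P,P),\qquad
\HOH_\bullet(\CA)\cong\Hom^\bullet(P,P\otimes p_2^*\omega_X[\dim X]),
$$
and that a semiorthogonal decomposition $\D^b(X)=\langle\CA_1,\dots,\CA_n\rangle$ splits $\HOH_\bullet(X)$ into canonical subspaces $\HOH_\bullet(\CA_i)$. In particular, at most $\dim\HOH_\bullet(X)$ components have nonzero Hochschild homology. He conjectured that no other nonzero components exist, and deduced from this that increasing chains of admissible subcategories of $\D^b(X)$ stabilize \cite[Conjecture~9.1, Corollary~9.4]{K}. The latter statement is known as the Noetherian Conjecture.

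The first conjecture was disproved by B\"ohning, Graf von Bothmer and Sosna~\cite{BGS}. Soon afterwards \emph{phantoms}, that is, nonzero admissible subcategories with vanishing Hochschild homology and Grothendieck group, were found in~\cite{GO,BGKS}. Krah~\cite{Kr} constructed one on a rational surface; see~\cite{MXY} for further examples on such surfaces. Recently Liu and Shen~\cite{LS} found a phantom in the derived category of an algebra with three vertices. These results remove the original argument for the Noetherian Conjecture but do not contradict it, since for this one needs infinitely many phantoms which are semiorthogonal to each other.

The aim of this paper is to produce such a collection on a variety of small dimension. Our main result, Theorem~\ref{main}, says that \emph{there are a smooth projective rational fourfold $X$ and nonzero admissible subcategories $\CP_0,\CP_1,\CP_2,\ldots\subset\D^b(X)$ such that}
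$$
\HOH_\bullet(\CP_n)=0,\qquad \Hom^\bullet(\CP_m,\CP_n)=0\quad\text{\emph{for all} }m\ne n.
$$
So both chain conditions fail in every dimension at least four, and on a fixed fourfold neither the length of a semiorthogonal decomposition nor the Hochschild cohomology of an admissible subcategory is bounded. The conjecture holds for curves. We do not settle it for surfaces and threefolds.

The proof has an algebraic and a geometric half. In the first, we tensor the phantom of Liu and Shen with the irreducible representations of $\mathfrak{sl}_2$. The resulting functors have orthogonal images, but they are not full, because $H^3(\mathfrak{sl}_2,\C)\ne0$. We remove this defect by modifying the underlying DG-algebra. The vanishing of the Grothendieck group of the phantom makes it possible to match the superfluous classes in pairs and to kill all of them, for all representations at once, by finitely many new generators. The idea of trading cells when a $K$-theoretic obstruction vanishes goes back to Wall~\cite{W}, and was applied to phantoms by Efimov~\cite{E}. What matters here is that the DG-algebra we obtain is concentrated in degrees at most $3$.

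In the second half we pass to a variety. By a theorem of Orlov~\cite{O2}, every category with a full exceptional collection is realized on an iterated projective bundle, but the dimension of this bundle grows with the size of the category. We show that for DG-algebras as above dimension four always suffices (Theorem~\ref{embed}). We reduce to a gluing of two quivers, represent the gluing bimodule by a vector bundle on a threefold, and replace this bundle by the ideal of a curve using a Bourbaki sequence, as in Rao's construction of space curves~\cite{R}. After that Orlov's method of gluing requires only a $\PP^1$-bundle.

\medskip

Section~\ref{prelim} fixes the language of twisted complexes and recalls the example of Liu and Shen. In Section~\ref{copies} we construct infinitely many orthogonal copies of their phantom. Section~\ref{reduction} contains the reduction to two quivers, and Section~\ref{geometry} the construction of the fourfold. In Section~\ref{final} we prove the main theorem and draw its consequences.

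\section{Preliminaries}\label{prelim}

\subsection{Notation}

The base field is $\C$, and functors between derived categories are derived. We enhance $\D^b(X)$ by twisted complexes~\cite{BK2} over the Dolbeault DG-category of vector bundles, on which pullbacks and tensor products are DG-functors. A DG-functor is called an \emph{embedding} if it induces quasiisomorphisms on complexes of morphisms. We use the same word for compositions of embeddings and inverses of quasiequivalences.

We need the following facts from~\cite{BK1}. An admissible subcategory of an $\Ext$-finite category with a full exceptional collection is saturated. A saturated full triangulated subcategory of $\D^b(X)$ is admissible. A finite semiorthogonal collection of admissible subcategories generates an admissible subcategory.

\subsection{Twisted complexes}

\begin{definition}
A DG-algebra $E$ is \emph{basic} if it is finite-dimensional, $E^{<0}=0$, and $E^0=\C e_1\oplus\dots\oplus\C e_r$, where the $e_v$ are closed orthogonal idempotents. The indices $v$ are its \emph{vertices}.
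\end{definition}

Let $Y$ be a DG-bimodule over a basic DG-algebra $E$. Put $Y_{wv}=e_wYe_v$. For collections $M=(M_v)$ and $N=(N_v)$ of finite-dimensional graded vector spaces put
$$
Y(M,N)=\bigoplus_{v,w}Y_{wv}\otimes\Hom(M_v,N_w).
$$
We write $Y^p(M,N)$ for the part coming from $Y^p$, and say that it has \emph{weight} $p$.

The DG-category $\Tw(E)$ has as objects the pairs $(M,\alpha)$, where $\alpha\in E(M,M)$ has total degree $1$ and $d\alpha+\alpha^2=0$. No nilpotence condition is imposed on $\alpha$. For two objects $(M,\alpha)$ and $(N,\beta)$ we equip $Y(M,N)$ with the differential
$$
\partial f=df+\beta f-(-1)^{|f|}f\alpha .
$$
For $Y=E$ this is the complex of morphisms in $\Tw(E)$. A homomorphism of basic DG-algebras which is the identity in degree $0$ induces a DG-functor between these categories.

Let $S_v$ be the object given by $\C$ in degree $0$ at the vertex $v$, with $\alpha=0$. Suppose that $E$ is \emph{directed}, that is, $E^{>0}_{wv}=0$ unless $v<w$. Then $\Tw(E)$ is the pretriangulated hull of the exceptional collection $S_1,\dots,S_r$. In particular, a DG-bimodule over $\Tw(E)$ which is acyclic on all pairs $(S_v,S_w)$ is acyclic.

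\subsection{Gluing}

Let $R_1,R_2$ be DG-categories and $B$ a right DG-module over $R_1\otimes R_2^{\mathrm{op}}$. The \emph{gluing} $R_1\sqcup_BR_2$ is the DG-category consisting of $R_1$ and $R_2$, with morphisms $B(\xi,\eta)$ from $\xi\in R_1$ to $\eta\in R_2$ and no morphisms in the other direction. A morphism $B\to B'$ induces a DG-functor between the gluings, which is a quasiequivalence if $B\to B'$ is a quasiisomorphism; see~\cite{KL,O2}.

\subsection{A phantom on three vertices}

\begin{theorem}[{\cite[Section~2 and the main theorem for $m=0$]{LS}}]\label{ls}
Consider the quiver with four arrows $1\to2$ and five arrows $2\to3$. There is a quotient $\Lambda$ of its path algebra by seven linearly independent quadratic relations, and an exceptional collection of $\Lambda$-modules $L_1,L_2,L_3$ with dimension vectors
$$
(3,2,1),\qquad(1,1,1),\qquad(1,2,4),
$$
such that $\CP=\langle L_1,L_2,L_3\rangle^\perp\subset\D^b(\Lambda)$ is nonzero, while $K_0(\CP)=0$ and $\HOH_\bullet(\CP)=0$.
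\end{theorem}

Let $F=F^0\oplus F^1\oplus F^2$ be the $\Ext$-algebra of the simple $\Lambda$-modules, with zero differential. It is basic and directed, and $F^2=F^1F^1$. There are no higher products, since no three elements of positive degree are composable. Thus $\Tw(F)$ is an enhancement of $\D^b(\Lambda)$, in which the $S_v$ are the simple modules and arbitrary modules are the pairs $(M,\alpha)$ with $M$ in degree $0$. We regard $\CP$ as a full DG-subcategory of $\Tw(F)$.

The three dimension vectors have determinant $1$, so there are integers $c_{vi}$ such that
\begin{equation}\label{cvi}
[S_v]=\sum_{i=1}^3c_{vi}[L_i]\quad\text{in }K_0(\D^b(\Lambda)).
\end{equation}

\section{Orthogonal copies of a phantom}\label{copies}

\subsection{Chevalley--Eilenberg complexes}

Let $\fg=\mathfrak{sl}_2$, and let $G=\bigwedge^\bullet\fg^\vee$ be its Chevalley--Eilenberg DG-algebra. Fix an orthonormal basis $\gamma_1,\gamma_2,\gamma_3$ of $\mathfrak{su}_2\subset\fg$, with dual basis $\gamma^1,\gamma^2,\gamma^3$. For a finite-dimensional representation $W$ let $\Omega=G\otimes W$ be its cochain complex. Recall that $H^0(\Omega)=W^\fg$ and $H^1(\Omega)=H^2(\Omega)=0$, see~\cite{CE}. Put
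$$
T^0=\Omega^0/W^\fg,\qquad T^j=\Omega^j/d\Omega^{j-1}\quad(j=1,2,3).
$$

\begin{lemma}\label{hodge}
Let $j\in\{1,3\}$ and $j'\in\{0,2\}$. There are linear maps $p_0,\dots,p_3:G^j\to G^{j'}$ such that for every $W$ the operator $p=p_0\otimes1+\sum_{k=1}^3p_k\otimes\gamma_k$ induces an isomorphism
$$
(\id,p):\Omega^j\longrightarrow T^j\oplus T^{j'}.
$$
\end{lemma}

\begin{proof}
Let $*$ be the Hodge star of $G$. For an $\mathfrak{su}_2$-invariant Hermitian metric on $W$, the adjoint of $d$ is $\delta=\pm{*}d{*}$. Take $p=\delta$ if $j'=j-1$, and $p=*$ if $j'=3-j$. This covers all four cases, and $p$ has the required form. By the Hodge decomposition of $\Omega$, in each case $p$ maps $d\Omega^{j-1}$ isomorphically onto $\delta\Omega^{j'+1}$. The latter space is a complement to the cocycles in $\Omega^{j'}$, so it projects isomorphically onto $T^{j'}$. Since $d\Omega^{j-1}$ is the kernel of the surjection $\Omega^j\to T^j$, the lemma follows.
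\end{proof}

Let $V_n$ be the irreducible representation of dimension $n+1$. The action $\theta_n\in\fg^\vee\otimes\End(V_n)$ makes it an object of $\Tw(G)$, and $G(V_m,V_n)$ is the complex $\Omega$ for $W=\Hom(V_m,V_n)$.

\subsection{The DG-algebra}

The construction depends on a parameter $t\in\C$. Let $L_i^t$ be the module $L_i$ with the action of all arrows multiplied by $t$. It is isomorphic to $L_i$ for $t\ne0$ and is semisimple for $t=0$. The complex $\bigoplus_wF(L_i^t,S_w)$ is a left DG-module over $F$, concentrated in degrees $0,1,2$ and generated in degree $0$. We make it a bimodule $K_{vi}$ by letting $F$ act on the right through the character $F\to\C e_v$. Then for $M,N\in\Tw(F)$ we have
\begin{equation}\label{kvi}
K_{vi}(M,N)\cong\Hom_\C(M_v,F(L_i^t,N)),
\end{equation}
where $M_v$ carries the differential given by the weight zero part of $\alpha$. This complex is acyclic if $t\ne0$ and $N\in\CP$.

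Consider the following finite list of pairs $(Y,G_Y)$, consisting of an $F$-bimodule and a $G$-bimodule. We call them \emph{blocks}.
\begin{itemize}
\item[$(0)$] One copy of $(F,G)$.
\item[$(+)$] For each $v,i$ with $c_{vi}>0$, take $c_{vi}$ copies of $(K_{vi},G[-1])$.
\item[$(-)$] For each $v,i$ with $c_{vi}<0$, take $-c_{vi}$ copies of $(K_{vi},G^{\ge1})$.
\end{itemize}
Let $\widetilde E=\bigoplus Y\otimes G_Y$, the sum over all blocks, be the trivial square zero extension of $F\otimes G$ by the other summands. It is a basic DG-algebra with three vertices, generated in degrees $0$ and~$1$. Put $E'=\widetilde E/\widetilde E^{>3}$.

For each block choose bases of the spaces $Y^i_{wv}$, which do not depend on $t$. A basis vector $y\in Y^i_{wv}$ is said to have \emph{type} $(w,v)$. Put $j(y)=3-i$ in the blocks $(0)$ and $(-)$, and $j(y)=2-i$ in the blocks $(+)$. Then
$$
(E')^3=\bigoplus_y\,y\otimes G^{j(y)}.
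$$
By~\eqref{cvi}, the sum over all basis vectors of type $(w,v)$ satisfies
$$
\sum_y(-1)^{j(y)+1}=\chi(S_v,S_w)-\sum_ic_{vi}\,\chi(L_i,S_w)=0.
$$
So we can divide all basis vectors into pairs $(y,y')$ of the same type, with $j(y)$ odd and $j(y')$ even. We fix such a division.

For each pair $(y,y')$ of type $(w,v)$ we adjoin to $E'_{wv}$ a copy of the vector space $G^{j(y)}$, placed in degree $2$. Denote its elements by $[g]$, for $g\in G^{j(y)}$. With the maps $p_k$ of Lemma~\ref{hodge} for $j=j(y)$ and $j'=j(y')$, we set
\begin{equation}\label{cells}
d[g]=y\otimes g+y'\otimes p_0g,\qquad
(e_w\otimes\gamma^k)\cdot[g]=[g]\cdot(e_v\otimes\gamma^k)=y'\otimes p_kg.
\end{equation}
The products of $[g]$ with the summands of $(E')^1$ other than $F^0\otimes G^1$ are set to zero. The result is a basic DG-algebra $E$ containing $E'$. Indeed, the formulas respect the idempotents, and every other instance of associativity, of the Leibniz rule, or of $d^2=0$ which involves some $[g]$ takes place in degree at least $4$. Note that
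\begin{equation}\label{cubic}
E^{>3}=0,\qquad E^3=E^1E^2 .
\end{equation}

\subsection{The functors}

Using the homomorphism $F\otimes G\to E$ we define DG-functors
$$
\Phi_n:\Tw(F)\to\Tw(E),\qquad(M,\alpha)\mapsto(M\otimes V_n,\ \alpha\otimes1+1\otimes\theta_n).
$$

\begin{theorem}\label{algebraic}
For all $t$ outside a countable set, the restrictions of the functors $\Phi_n$ to $\CP$ are embeddings, and $E(\Phi_mM,\Phi_nN)$ is acyclic for all $M,N\in\CP$ and $m\ne n$.
\end{theorem}

\begin{proof}
Fix $m$ and $n$. Put $\Omega=G(V_m,V_n)$ and $\Omega_Y=G_Y(V_m,V_n)$, so that $\Omega_Y$ is one of $\Omega$, $\Omega[-1]$, $\Omega^{\ge1}$. For all $M,N\in\Tw(F)$ the complex $E'(\Phi_mM,\Phi_nN)$ is the quotient of $\bigoplus Y(M,N)\otimes\Omega_Y$ by its part of weight greater than $3$.

Let $\Theta_Y\subset\Omega_Y$ be the space of cocycles in the lowest term. It is $\Hom_\fg(V_m,V_n)$ in the blocks $(0)$ and $(+)$, and $d\Omega^0$ in the blocks $(-)$. It lies in degree at most $1$, so we get a subcomplex
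\begin{equation}\label{sub}
\bigoplus Y(M,N)\otimes\Theta_Y\ \subset\ E(\Phi_mM,\Phi_nN).
\end{equation}
This subcomplex is stable under composition with morphisms of $\Tw(F)$ on both sides. Hence the quotient $\Xi(M,N)$ is a DG-bimodule over $\Tw(F)$. We claim that it is acyclic for all but finitely many $t$.

It is enough to consider $M=S_v$ and $N=S_w$. Then $\Xi(S_v,S_w)$ is a finite-dimensional complex whose differential depends polynomially on $t$, so it suffices to prove its acyclicity for $t=0$. In this case all complexes $Y(S_v,S_w)=Y_{wv}$ have zero differential. Therefore the subcomplex of $\Xi(S_v,S_w)$ coming from $E'$ is a direct sum over the basis vectors $y$ of type $(w,v)$. The summand of $y$ is the complex $\Omega_Y/\Theta_Y$, cut off after the term coming from $\Omega^{j(y)}$ and shifted so that this term has degree $3$. Since $H^1(\Omega)=H^2(\Omega)=0$, its only cohomology is $T^{j(y)}$, in degree $3$.

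The quotient of $\Xi(S_v,S_w)$ by this subcomplex is the sum of the spaces $\Omega^{j(y)}$ over the pairs $(y,y')$ of type $(w,v)$, placed in degree $2$. For $f\in\Hom(V_m,V_n)$ the formulas~\eqref{cells} give
$$
\partial([g]\otimes f)=y\otimes g\otimes f+y'\otimes\Big(p_0g\otimes f+\sum_kp_kg\otimes(\gamma_kf-f\gamma_k)\Big).
$$
So the connecting homomorphism is the direct sum of the maps $(\id,p):\Omega^{j(y)}\to T^{j(y)}\oplus T^{j(y')}$. It is bijective by Lemma~\ref{hodge}, which proves the claim.

Now choose $t\ne0$ such that $\Xi$ is acyclic for all $m$ and $n$. Then~\eqref{sub} is a quasiisomorphism. If $N\in\CP$, the blocks $(+)$ and $(-)$ contribute acyclic summands to its left side by~\eqref{kvi}. Thus the natural map
$$
F(M,N)\otimes\Hom_\fg(V_m,V_n)\longrightarrow E(\Phi_mM,\Phi_nN)
$$
is a quasiisomorphism, and Schur's lemma finishes the proof.
\end{proof}

\section{Reduction to a gluing of two quivers}\label{reduction}

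In this section and the next, $E$ is an arbitrary basic DG-algebra with $r$ vertices which satisfies~\eqref{cubic}. We may adjoin to $E_{wv}$ a pair of elements $u,du$ of degrees $1,2$, annihilated on both sides by all elements of positive degree. This preserves~\eqref{cubic}, and adds an acyclic direct summand to the complex of morphisms between any two objects of $\Tw(E)$. Since our aim is to embed $\Tw(E)$, we may therefore assume that for some integer $s\ge2$
\begin{equation}\label{pad}
\dim E^1_{wv}+\delta_{vw}=s\qquad\text{for all }v,w.
\end{equation}

\subsection{A directed algebra}

Let $\widehat E=E\oplus E\eps$ be the graded algebra defined by
$$
\deg\eps=1,\qquad\eps^2=0,\qquad\eps u-(-1)^{|u|}u\eps=du\quad(u\in E).
$$
Let $A$ be the basic DG-algebra with zero differential and vertices $(i,v)$, $0\le i\le3$, in which the morphisms from $(i,v)$ to $(j,w)$ are $\widehat E^{\,j-i}_{wv}$, placed in degree $j-i$. It is directed. We call $i$ the \emph{level} of the vertex $(i,v)$.

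For a collection $M=(M_v)$ put $\widehat M_{(i,v)}=M_v$. For $f\in\widehat E(M,N)$ let $\widehat f\in A(\widehat M,\widehat N)$ be the matrix whose entry from level $i$ to level $j$ is the weight $j-i$ part of $f$. The map $f\mapsto\widehat f$ is multiplicative. If $(M,\alpha)$ and $(N,\beta)$ are objects of $\Tw(E)$ and $f\in E(M,N)$, then
$$
(\alpha+\eps)^2=0,\qquad\partial f=(\beta+\eps)f-(-1)^{|f|}f(\alpha+\eps).
$$
So $(M,\alpha)\mapsto(\widehat M,\widehat\alpha+\widehat\eps)$ is a DG-functor $\Tw(E)\to\Tw(A)$.

\begin{lemma}\label{unroll}
This functor is an embedding.
\end{lemma}

\begin{proof}
Filter $E$ by the ideals $E^{\ge p}$, and $\widehat E$ by $E^{\ge p}\oplus E^{\ge p}\eps$. This gives finite filtrations of $E(M,N)$ and $A(\widehat M,\widehat N)$ by subcomplexes. For $0\le p\le 3$, the $p$-th factor of the first is $H=E^p(M,N)$, with the differential induced by the weight zero parts of $\alpha$ and $\beta$. The $p$-th factor of the second consists of entries $f_i$ from level $i$ to level $i+p$, and entries $g_i\eps$ from level $i$ to level $i+p+1$, where $f_i,g_i\in H$. Up to signs, it is the cone, shifted by $-1$, of the map
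$$
H^{\oplus(4-p)}\to H^{\oplus(3-p)},\qquad(f_i)\mapsto(f_i-f_{i+1}).
$$
This map is surjective, and its kernel is the diagonal, which is the image of $H$ under $f\mapsto\widehat f$.
\end{proof}

\subsection{The gluing bimodule}

Regard $A$ as a DG-category. Let $R_1$ be its part of levels $0,1$ and $R_2$ its part of levels $2,3$. Then $A=R_1\sqcup_BR_2$ for a bimodule $B$.

Let $Q$ be the quiver with vertices $a_1,\dots,a_r,b_1,\dots,b_r$ and with $s$ arrows $a_v\to b_w$ for all $v,w$. Let $R$ be the $\Ext$-category of its simple representations. Apart from the identities, its morphisms are $R(a_v,b_w)=\C^s[-1]$. By~\eqref{pad} we may identify
$$
R_1=R,\quad(0,v)=a_v,\quad(1,v)=b_v;\qquad\quad R_2^{\mathrm{op}}=R,\quad(3,v)=a_v,\quad(2,v)=b_v .
$$
Thus $B$ is a right DG-module over $R\otimes R$.

Put $\Gamma=\C Q\otimes\C Q$. The functor $\RHom$ from the sum of the simple modules identifies $\D^b(\C Q)$ with the derived category of right DG-modules over $R$ with finite-dimensional cohomology. In the same way, and compatibly with external products, it identifies $\D^b(\Gamma)$ with the corresponding category for $R\otimes R$. Simple modules correspond to representable DG-modules. We use these identifications without further notice, and write $\mathcal H^p$ for the cohomology modules of an object of $\D^b(\Gamma)$. Note that for a DG-module $Y$ and a vertex $\xi$, the number $\dim H^p(Y(\xi))$ is the multiplicity of the indecomposable injective $\mathsf I_\xi$ in the $p$-th term of a minimal injective resolution of $Y$.

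\begin{lemma}\label{twoterm}
The module $\mathcal H^p(B[1])$ is zero for $p\ne0,1$, and $\mathcal H^1(B[1])$ vanishes at all vertices $(b_v,b_w)$.
\end{lemma}

\begin{proof}
The values of $B[1]$ lie in degree $0$ at the vertices $(b_v,b_w)$, in degree $1$ at $(a_v,b_w)$ and $(b_v,a_w)$, and in degree $2$ at $(a_v,a_w)$. So $B[1]$ is a complex $\mathsf I^0\to\mathsf I^1\to\mathsf I^2$ of sums of the corresponding injectives. The injective representations $\mathsf I_{a_v}$ of $Q$ are simple. Hence $\mathsf I^1$ vanishes at $(b_v,b_w)$, and $\mathsf I^2$ is semisimple.

It remains to show that $\mathcal H^2=\mathcal H^2(B[1])$ is zero. For a simple $\Gamma$-module $S$ the map $\Ext^2(S,B[1])\to\Hom(S,\mathcal H^2)$ is surjective, because $\mathsf I^2$ is semisimple. It kills all products $\Ext^1(S',B[1])\circ\Ext^1(S,S')$ with $S'$ simple, because $\Ext^{-1}(S',\mathcal H^2)=0$. These products span $\Ext^2(S,B[1])$, since $\widehat E^3=\widehat E^1\widehat E^2$ by~\eqref{cubic}. Thus $\mathcal H^2$ has no simple submodules.
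\end{proof}

For $M\in\Tw(E)$ let $\widehat M_1\in\Tw(R_1)$ and $\widehat M_2\in\Tw(R_2)$ be the parts of $\widehat M$ of levels $0,1$ and $2,3$.

\begin{definition}
An object $Y\in\D^b(\Gamma)$ is \emph{invisible} if $Y(\widehat M_1,\widehat N_2)$ is acyclic for all $M,N\in\Tw(E)$.
\end{definition}

Invisible objects form a triangulated subcategory. They allow us to get rid of $\mathcal H^1$.

\begin{lemma}\label{invisible}
There are a finite-dimensional $\Gamma$-module $B'$ and a morphism $B[1]\to B'$ in $\D^b(\Gamma)$ whose cone is invisible.
\end{lemma}

\begin{proof}
Let $U$ be the right $R$-module whose only nonzero values are $U(b_1)=\C$ and $U(a_1)=\C[-1]$, with $\eps$ acting by an isomorphism and $E^1$ acting by zero. We use this definition both for $R=R_1$ and for $R=R_2^{\mathrm{op}}$. Up to shift, the values of $U$ on $\widehat M_1$ and on $\widehat N_2$ are the cones of the identity maps of $M_v^\vee$ and $N_v$, where $v=1$. So $U\boxtimes Y$ and $Y\boxtimes U$ are invisible for every $Y\in\D^b(\C Q)$.

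As an object of $\D^b(\C Q)$, the module $U$ is a complex $\mathsf I_{b_1}\to\mathsf I_{a_1}$ with nonzero, hence surjective, differential. Thus it is a representation of $Q$, of dimension at least $s-1>0$ at each source $a_v$. Therefore it has a nonzero morphism to every nonzero representation supported at the sources.

Now suppose that $Y\in\D^b(\Gamma)$ has the properties of $B[1]$ listed in Lemma~\ref{twoterm}, and that $H=\mathcal H^1(Y)$ is nonzero. For some vertex $\eta$ of $Q$, one of the representations $H(-,\eta)$ and $H(\eta,-)$ is nonzero and supported at the sources. Indeed, we can take $\eta$ among the $b_w$ unless $H$ is supported at the vertices $(a_v,a_w)$, and then we take $\eta$ among the $a_w$. By symmetry, assume that this representation is $H(-,\eta)$. If $\mathsf P_\eta$ is the indecomposable projective at $\eta$, then
$$
\Hom_\Gamma(U\boxtimes\mathsf P_\eta,H)=\Hom_Q(U,H(-,\eta))\ne0.
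$$
The module $U\boxtimes\mathsf P_\eta$ has projective dimension at most $1$. So a nonzero element of this space lifts to a morphism $(U\boxtimes\mathsf P_\eta)[-1]\to Y$. Its cone again has cohomology only in degrees $0$ and~$1$, and its $\mathcal H^1$ is a proper quotient of $H$. We start with $Y=B[1]$ and repeat this step until $\mathcal H^1$ vanishes.
\end{proof}

\begin{proposition}\label{reduce}
There are a finite-dimensional $\Gamma$-module $B'$ and an embedding of $\Tw(E)$ into the pretriangulated hull of $R\sqcup_{B'}R^{\mathrm{op}}$.
\end{proposition}

\begin{proof}
Take $B'$ from Lemma~\ref{invisible}. After replacing it by a quasiisomorphic DG-module, we have a morphism of DG-modules $B\to B'[-1]$ with invisible cone $Y$. It induces a DG-functor $A\to R_1\sqcup_{B'[-1]}R_2$, and hence a DG-functor between the pretriangulated hulls.

The complex $A(\widehat M,\widehat N)$ has a subcomplex $B(\widehat M_1,\widehat N_2)$ with quotient $R_1(\widehat M_1,\widehat N_1)\oplus R_2(\widehat M_2,\widehat N_2)$, and the functor changes only the subcomplex. So the map which it induces on $A(\widehat M,\widehat N)$ has cone quasiisomorphic to $Y(\widehat M_1,\widehat N_2)$, which is acyclic. It remains to apply Lemma~\ref{unroll} and to note that a shift of the bimodule does not change the pretriangulated hull of a gluing.
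\end{proof}

\section{Geometric realization}\label{geometry}

\subsection{A threefold}

The quiver $Q$ can be realized by line bundles on a weighted projective line in the sense of~\cite{GL}. The following threefold serves as a substitute for the product of two such lines.

Let $Z_0=\PP^1\times\PP^1\times\PP^1$ and $\Pi=\PP^1\times\PP^1\times\{0\}$. Fix a set $\Sigma\subset\PP^1$ of $s+2r$ points. For $I,J\subset\Sigma$ let $\CI_{I,J}\subset\CO_{Z_0}$ be the ideal of the curve $(I\times\PP^1)\cup(\PP^1\times J)\subset\Pi$. There is an exact sequence
\begin{equation}\label{grid}
0\to\CO_{Z_0}(0,0,-1)\to\CI_{I,J}\to\CO_\Pi(-|I|,-|J|)\to0.
\end{equation}
Let $\sigma:Z\to Z_0$ be the normalized blowup of the product $\CI_{\Sigma,\varnothing}\,\CI_{\varnothing,\Sigma}\,\CI_{\Sigma,\Sigma}$. Locally each $\CI_{I,J}$ is trivial or equal to one of these three factors. So on $Z$ we have invertible ideals
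$$
\CJ_{I,J}=\CI_{I,J}\cdot\CO_Z,\qquad\CK_{I,J}=\CJ_{I,\varnothing}\otimes\CJ_{\varnothing,J}\subset\CJ_{I,J}.
$$

\begin{lemma}\label{push}
The threefold $Z$ is smooth. For all $I,J,I',J'\subset\Sigma$ we have
$$
\sigma_*(\CJ_{I',J'}^{-1}\otimes\CJ_{I,J})=\sigma_*(\CK_{I',J'}^{-1}\otimes\CJ_{I,J})=\CI_{I\setminus I',\,J\setminus J'}.
$$
That is, the higher direct images vanish, and the equalities hold in the sheaf of rational functions.
\end{lemma}

\begin{proof}
Recall that for the blowup of a smooth curve in a smooth threefold, with exceptional divisor $D$, the pushforwards of $\CO$ and $\CO(D)$ are both $\CO$, and the pushforward of $\CO(-D)$ is the ideal of the curve. This proves the lemma away from the nodes $\Sigma\times\Sigma\times\{0\}$.

At a node take coordinates $x,y,z$ in which the three ideals are $(x,z)$, $(y,z)$ and $(xy,z)$. Then $\sigma$ is toric. If $n_x,n_y,n_z$ are the coordinates on the positive octant, the fan is cut out by the planes $n_z=n_x$, $n_z=n_y$ and $n_z=n_x+n_y$. Besides the basis vectors $u_x,u_y,u_z$ it has the rays $u_1=(1,0,1)$, $u_2=(0,1,1)$ and $u_3=(1,1,1)$. Its maximal cones are
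$$
\langle u_x,u_y,u_3\rangle,\quad\langle u_x,u_1,u_3\rangle,\quad\langle u_y,u_2,u_3\rangle,\quad\langle u_1,u_2,u_3\rangle,\quad\langle u_1,u_2,u_z\rangle.
$$
This fan is obtained by inserting successively $u_1=u_x+u_z$, $u_2=u_y+u_z$ and $u_3=u_1+u_y$. So locally $\sigma$ is a composition of three blowups of smooth curves, and $Z$ is smooth.

Let $D_1,D_2,D_3$ be the total transforms of the three exceptional divisors. Their multiplicities along the divisors of $u_1,u_2,u_3$ are $(1,0,1)$, $(0,1,0)$ and $(0,0,1)$. Hence
$$
\fa:=(x,z)\CO_Z=\CO(-D_1),\quad\fb:=(y,z)\CO_Z=\CO(-D_2-D_3),\quad\fc:=(xy,z)\CO_Z=\CO(-D_1-D_2).
$$
We have to push forward the ratios with numerator in $\{\CO,\fa,\fb,\fc\}$ and denominator in $\{\CO,\fa,\fb,\fc,\fa\fb\}$. The fan is symmetric in $x$ and $y$, and up to this symmetry there are three cases.

The ratios $\CO$, $\fa^{-1}$, $\fc^{-1}$, $(\fa\fb)^{-1}$, $\fa\fc^{-1}$ and $\fc(\fa\fb)^{-1}$ are given by the divisors $0$, $D_1$, $D_1+D_2$, $D_1+D_2+D_3$, $D_2$ and $D_3$. Pushing forward one blowup at a time, we get $\CO$.

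The ratios $\fa$, $\fa\fb^{-1}$ and $\fc\fb^{-1}$ are given by $-D_1$, $-D_1+D_2+D_3$ and $-D_1+D_3$. In the same way we get $(x,z)$.

Finally, pushing forward the Koszul sequence $0\to\fc^{-1}\to\CO^{\oplus2}\to\fc\to0$ of the generators $xy$ and $z$, we get $\sigma_*\fc=(xy,z)$. In each case this is the asserted ideal.
\end{proof}

\begin{corollary}\label{kunneth}
We have
$$
\Hom^\bullet(\CJ_{I',J'},\CJ_{I,J})=\Hom^\bullet(\CK_{I',J'},\CJ_{I,J})=H^\bullet\big(\Pi,\CO(-|I\setminus I'|,-|J\setminus J'|)\big),
$$
and the tensor product of morphisms gives an isomorphism
$$
\Hom^\bullet(\CJ_{I',\varnothing},\CJ_{I,\varnothing})\otimes\Hom^\bullet(\CJ_{\varnothing,J'},\CJ_{\varnothing,J})\longrightarrow\Hom^\bullet(\CK_{I',J'},\CJ_{I,J}).
$$
\end{corollary}

\begin{proof}
The first claim follows from Lemma~\ref{push} and~\eqref{grid}, since $\CO_{Z_0}(0,0,-1)$ is acyclic. By the same lemma, the second map is the cup product on $Z_0$ induced by multiplication of ideals. Restriction to $\Pi$ is multiplicative and turns this map into the K\"unneth isomorphism.
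\end{proof}

Write $\Sigma=\Sigma_0\sqcup\{x_1,\dots,x_r\}\sqcup\{x'_1,\dots,x'_r\}$ with $|\Sigma_0|=s$. To the vertices of $Q$ assign the subsets
$$
I(a_v)=\{x_v\},\qquad I(b_w)=\Sigma_0\cup\{x'_w\}.
$$
In subscripts we write $\xi$ instead of $I(\xi)$. For distinct vertices $\xi,\eta$ the set $I(\eta)\setminus I(\xi)$ has $s+1$ elements if $(\xi,\eta)=(a_v,b_w)$, and one element otherwise. So by Corollary~\ref{kunneth} each of the families $\{\CJ_{\xi,\varnothing}\}$ and $\{\CJ_{\varnothing,\eta}\}$ has $\Ext$-category $R$. No two morphisms of positive degree in $R$ are composable. Hence any choice of representing cocycles gives embeddings of $R$ into the DG-category of vector bundles on $Z$. Their tensor product is a DG-functor on $R\otimes R$ which takes $(\xi,\eta)$ to $\CK_{\xi,\eta}$. It defines an exact functor
$$
\Psi:\D^b(Z)\to\D^b(\Gamma),\qquad\Psi(\CF)(\xi,\eta)=\RHom(\CK_{\xi,\eta},\CF).
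$$

\begin{lemma}\label{bundle}
Every finite-dimensional $\Gamma$-module is isomorphic to $\Psi(\CE)$ for a vector bundle $\CE$ which is an iterated extension of line bundles $\CJ_{\xi,\eta}$.
\end{lemma}

\begin{proof}
The inclusion $\CK_{\xi,\eta}\subset\CJ_{\xi,\eta}$ gives a morphism from the DG-module represented by $(\xi,\eta)$ to $\Psi(\CJ_{\xi,\eta})$. It is a quasiisomorphism by the second part of Corollary~\ref{kunneth}. So the objects $\Psi(\CJ_{\xi,\eta})$ are the simple $\Gamma$-modules. By the Yoneda lemma, $\Psi$ acts on morphisms between these line bundles as the restriction map
$$
\Hom^\bullet(\CJ_{\xi',\eta'},\CJ_{\xi,\eta})\to\Hom^\bullet(\CK_{\xi',\eta'},\CJ_{\xi,\eta}),
$$
which is bijective by the first part. Thus $\Psi$ is fully faithful on the triangulated category generated by the $\CJ_{\xi,\eta}$. In particular all extensions lift, and we conclude by induction on the length of the module.
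\end{proof}

\subsection{A fourfold}

We use the following standard form of the Bourbaki sequence. Let $\CF$ be a globally generated vector bundle of rank $\rho\ge1$ on a smooth projective threefold. Then a general map $\CO^{\oplus(\rho-1)}\to\CF$ is injective and drops rank along a smooth curve $C$, possibly empty or disconnected, and its cokernel is $\CI_C\otimes\det\CF$. Smoothness follows from Kleiman's transversality theorem~\cite{Kl}, since the rank drops by two in codimension $6$. The cokernel is given by the Hilbert--Burch theorem.

\begin{proposition}\label{fourfold}
For every finite-dimensional $\Gamma$-module $B'$ there are a smooth projective rational fourfold $X$ and an exceptional collection of $4r$ line bundles on $X$ whose DG-category is quasiequivalent to $R\sqcup_{B'}R^{\mathrm{op}}$.
\end{proposition}

\begin{proof}
Put $\CN=\sigma^*\CO_{Z_0}(-|\Sigma|,-|\Sigma|,-1)$. By Lemma~\ref{push} we have $\sigma_*\CK_{\xi,\eta}^{-1}=\CO$, hence $\Psi(\CN)=0$. After twisting~\eqref{grid} by $\CO(|\Sigma|,|\Sigma|,1)$, both outer terms are globally generated and have no higher cohomology. So the same holds for the middle term, and therefore for $\CJ_{I,J}\otimes\CN^{-1}$. It then holds for all iterated extensions of these line bundles.

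Choose $\CE$ with $\Psi(\CE)\cong B'$ as in Lemma~\ref{bundle}, and let $\rho$ be its rank. The bundle $(\CE\oplus\CN)\otimes\CN^{-1}$ is globally generated, so there is an exact sequence
$$
0\to\CN^{\oplus\rho}\to\CE\oplus\CN\to\CI_C\otimes\CL_0\to0,
$$
where $C\subset Z$ is a smooth curve and $\CL_0$ is a line bundle. It follows that $\Psi(\CI_C\otimes\CL_0)\cong B'$.

Let $\tau:Z'\to Z$ be the blowup of $C$, with exceptional divisor $D$, and put $\CL=\tau^*\CL_0(-D)$. Let $X\to Z'$ be the $\PP^1$-bundle of rank one quotients of $\CL\oplus\tau^*\CN$. It is a smooth projective rational fourfold. For the projection $\pi:X\to Z$ we have
$$
\pi_*\CO_X=\CO_Z,\qquad\pi_*\CO_X(-1)=0,\qquad\pi_*\CO_X(1)=(\CI_C\otimes\CL_0)\oplus\CN.
$$
Consider the two families of line bundles
$$
\pi^*\CJ_{\xi,\varnothing}\qquad\text{and}\qquad\pi^*\CJ_{\varnothing,\eta}^{-1}\otimes\CO_X(1),
$$
indexed by the vertices of $Q$. By the first equality their DG-categories are quasiequivalent to $R$ and $R^{\mathrm{op}}$. By the second, all $\Ext$ groups from the second family to the first vanish. By the third, the bimodule of morphisms from the first family to the second is
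$$
\RHom(\pi^*\CK_{\xi,\eta},\CO_X(1))\cong\Psi(\pi_*\CO_X(1))(\xi,\eta)\cong B'(\xi,\eta).
$$
So the two families together form the required collection.
\end{proof}

Combining Propositions~\ref{reduce} and~\ref{fourfold}, we obtain the embedding theorem.

\begin{theorem}\label{embed}
Let $E$ be a basic DG-algebra with $r$ vertices such that $E^{>3}=0$ and $E^3=E^1E^2$. Then there are a smooth projective rational fourfold $X$ and an embedding of $\Tw(E)$ into a subcategory of $\D^b(X)$ generated by an exceptional collection of $4r$ line bundles.
\end{theorem}

\section{The Noetherian Conjecture}\label{final}

\begin{theorem}\label{main}
There are a smooth projective rational fourfold $X$ and phantom subcategories $\CP_n\subset\D^b(X)$, $n\ge0$, such that $\Hom^\bullet(\CP_m,\CP_n)=0$ for all $m\ne n$. All of them are quasiequivalent to the category $\CP$ of Theorem~\ref{ls}, and all are contained in the subcategory generated by one exceptional collection of twelve line bundles.
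\end{theorem}

\begin{proof}
Let $E$ be the DG-algebra of Section~\ref{copies}, with $t$ chosen as in Theorem~\ref{algebraic}. It has three vertices and satisfies~\eqref{cubic}. So Theorem~\ref{embed} gives a fourfold $X$ and an embedding of $\Tw(E)$ into a subcategory generated by an exceptional collection of twelve line bundles. Compose this embedding with the functors $\Phi_n$. By Theorem~\ref{algebraic} we get embeddings $\CP\to\D^b(X)$ whose images $\CP_n$ are pairwise orthogonal. The category $\CP$ is admissible in $\D^b(\Lambda)$, hence saturated, so each $\CP_n$ is admissible. It is a phantom by Theorem~\ref{ls}.
\end{proof}

\begin{corollary}\label{chains}
For every $d\ge4$ there is a smooth projective rational variety $X$ of dimension $d$ with the following properties.
\begin{enumerate}
\item The category $\D^b(X)$ has an infinite strictly increasing chain of admissible subcategories with zero Hochschild homology. It also has an infinite strictly decreasing chain of admissible subcategories, each with Hochschild homology $\HOH_\bullet(X)$.
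\item It has semiorthogonal decompositions with arbitrarily many nonzero components.
\item The dimension of $\HOH^0(\CA)$ is unbounded as $\CA$ runs through its admissible subcategories.
\end{enumerate}
\end{corollary}

\begin{proof}
Take the product of the fourfold of Theorem~\ref{main} with $\PP^{d-4}$, and pull the $\CP_n$ back to it. The subcategories $\CA_n=\CP_0\oplus\dots\oplus\CP_n$ are admissible, and
$$
\D^b(X)=\langle\CP_0,\dots,\CP_n,{}^\perp\CA_n\rangle.
$$
This proves (2). By additivity \cite[Corollary~7.5]{K} the chains $\CA_n$ and ${}^\perp\CA_n$ are as required in (1). Finally, orthogonality gives $\HOH^0(\CA_n)\cong\HOH^0(\CP)^{\oplus(n+1)}$, and $\HOH^0(\CP)\ne0$ because $\CP\ne0$.
\end{proof}

In slightly higher dimension the same happens in every birational class.

\begin{corollary}
Let $Y$ be $\PP^4$, or any smooth projective variety of dimension at least $6$. Then some iterated blowup of $Y$ with smooth centers has the properties {\rm(1)--(3)} of Corollary~\ref{chains}.
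\end{corollary}

\begin{proof}
Let $X$ be the fourfold of Theorem~\ref{main}. It suffices to embed $\D^b(X)$ into the derived category of an iterated blowup of $Y$. Resolving a birational map from $\PP^4$ to $X$, we get an iterated blowup $X'$ of $\PP^4$ with a birational morphism to $X$. The pullback $\D^b(X)\to\D^b(X')$ is an embedding, which settles the first case.

If $\dim Y\ge6$, blow up a point of $Y$ and choose a linear $\PP^4$ in the exceptional divisor. Then blow up the ambient variety successively in the centers of $X'\to\PP^4$. The strict transform of $\PP^4$ is $X'$, and it has codimension at least $2$. The derived category of the blowup along it contains $\D^b(X')$ by~\cite{O1}.
\end{proof}

\begin{remark}
The Noetherian Conjecture holds for curves. Every proper nonzero admissible subcategory of $\D^b(\PP^1)$ is generated by a line bundle, and curves of positive genus have no such subcategories~\cite{Ok}. Thus only dimensions $2$ and $3$ remain. In our construction the fourth dimension appears only at the last step. The two quivers and the gluing bimodule are already present on the threefold $Z'$, and the $\PP^1$-bundle serves only to remove the morphisms in the opposite direction. We do not know how to remove them on a threefold.
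\end{remark}

\begin{thebibliography}{BGKS}

\bibitem[BGKS]{BGKS} C.~B\"ohning, H.-C.~Graf von Bothmer, L.~Katzarkov, P.~Sosna, \emph{Determinantal Barlow surfaces and phantom categories}, J. Eur. Math. Soc. \textbf{17} (2015), 1569--1592.

\bibitem[BGS]{BGS} C.~B\"ohning, H.-C.~Graf von Bothmer, P.~Sosna, \emph{On the derived category of the classical Godeaux surface}, Adv. Math. \textbf{243} (2013), 203--231.

\bibitem[BK1]{BK1} A.~Bondal, M.~Kapranov, \emph{Representable functors, Serre functors, and mutations}, Math. USSR-Izv. \textbf{35} (1990), 519--541.

\bibitem[BK2]{BK2} A.~Bondal, M.~Kapranov, \emph{Enhanced triangulated categories}, Math. USSR-Sb. \textbf{70} (1991), 93--107.

\bibitem[CE]{CE} C.~Chevalley, S.~Eilenberg, \emph{Cohomology theory of Lie groups and Lie algebras}, Trans. Amer. Math. Soc. \textbf{63} (1948), 85--124.

\bibitem[E]{E} A.~Efimov, \emph{Wall finiteness obstruction for DG categories}, preprint, 2023.

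\bibitem[GL]{GL} W.~Geigle, H.~Lenzing, \emph{A class of weighted projective curves arising in representation theory of finite dimensional algebras}, Lecture Notes in Math. \textbf{1273}, Springer, 1987, 265--297.

\bibitem[GO]{GO} S.~Gorchinskiy, D.~Orlov, \emph{Geometric phantom categories}, Publ. Math. IH\'ES \textbf{117} (2013), 329--349.

\bibitem[Kl]{Kl} S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[Kr]{Kr} J.~Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024), 1009--1018.

\bibitem[K]{K} A.~Kuznetsov, \emph{Hochschild homology and semiorthogonal decompositions}, arXiv:0904.4330.

\bibitem[KL]{KL} A.~Kuznetsov, V.~Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015), no.~13, 4536--4625.

\bibitem[LS]{LS} Y.~Liu, Y.~Shen, \emph{Phantom categories on 3-vertex directed DG quivers}, arXiv:2609.27191.

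\bibitem[MXY]{MXY} S.~Ma, Y.~Xiong, S.~Yang, \emph{Echoes of phantoms on rational surfaces}, arXiv:2608.11796.

\bibitem[Ok]{Ok} S.~Okawa, \emph{Semi-orthogonal decomposability of the derived category of a curve}, Adv. Math. \textbf{228} (2011), 2869--2873.

\bibitem[O1]{O1} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. \textbf{41} (1993), 133--141.

\bibitem[O2]{O2} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. \textbf{302} (2016), 59--105.

\bibitem[R]{R} A.~P.~Rao, \emph{Liaison among curves in $\PP^3$}, Invent. Math. \textbf{50} (1979), 205--217.

\bibitem[W]{W} C.~T.~C.~Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. \textbf{81} (1965), 56--69.

\end{thebibliography}

\end{document}
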